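# Zimmer's conjecture for non-split groups: counting roots with multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** An, Brown and Zhang proved Zimmer's conjecture for lattices in six families of non-split semisimple groups. We give a shorter proof with no case analysis, which applies to every semisimple group whose simple factors have real rank at least 2. It rests on one inequality: a root occurs among the fiberwise Lyapunov exponents at least as many times as the measure lacks invariance in its root space.

## 1. Introduction

Throughout, $G$ is a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least 2. Let $\Gamma\subset G$ be a lattice, $M$ a closed manifold, and $\alpha:\Gamma\to\mathrm{Diff}^{1+\kappa}(M)$ an action, with $0<\kappa\le1$. Let $v(G)$ be the least codimension of a proper parabolic subgroup. Let $v(G_{\rm cpt})$ be the least codimension of a proper closed subgroup of the compact form of the complexification.

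**Theorem A.**

1. If $\dim M<v(G)$, then $\alpha$ preserves a continuous Riemannian metric. The same holds if $\dim M=v(G)$ and $\alpha$ preserves a smooth volume density.
2. If $\dim M<\min\{v(G),v(G_{\rm cpt})\}$, then $\alpha(\Gamma)$ is finite.

### Previous results

Brown, Fisher and Hurtado [BFH22, BFH26] proved this with $v(G)$ replaced by a number $r(G)\le v(G)$, which equals $v(G)$ for split groups. Zhang [Zh] treated cocompact lattices in $\mathrm{SL}(n,\mathbb C)$. The strongest result I know without an invariant measure is the main theorem of An, Brown and Zhang [ABZ, Theorem 1.3]. It covers $\dim M<v(G)$ for complex groups, for $EII$, and for $\mathrm{SL}(n,\mathbb H)$, $\mathrm{SO}^+(m,n)$, $\mathrm{SU}(m,n)$ and $\mathrm{SO}^*(2n)$ in certain ranges of parameters. Theorem A contains it, as well as their results for volume-preserving actions and for $\mathrm{Sp}(m,n)$.

Lee and Miller [LM] recently settled the smooth volume-preserving conjecture. Their method requires an invariant measure on $M$ and higher regularity.

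### What is new

Let $X=(G\times M)/\Gamma$, where $(g,p)\sim(g\gamma,\alpha(\gamma)^{-1}p)$. The group $G$ acts on the left, and $X$ fibers over $G/\Gamma$. Call a probability measure on $X$ *admissible* if it projects to Haar measure. Admissible measures form a weak\* compact convex set.

Let $|g|$ be the distance from $g$ to the identity in a right-invariant Riemannian metric. By [LMR], $\|\alpha(\gamma)\|_{C^{1+\kappa}}\le Ce^{C|\gamma|}$. Embed $M$ in a Euclidean space. For large $C'$, the formula
$$|v|_g^2=\sum_{\gamma\in\Gamma}e^{-C'|g\gamma|}\,|D\alpha(\gamma)^{-1}v|^2\tag{1}$$
defines a metric on the fibers of $X$. It is Hölder on $M$ with norm $O(e^{C'|g|})$, and replacing $g$ by $g'g$ changes it by a factor at most $e^{C'|g'|}$. Thus each element of $G$ has bounded continuous fiberwise derivative.

Let $A=\exp\mathfrak a$ be a maximal split Cartan subgroup, with restricted root spaces $\mathfrak g_\beta$. The fiberwise Lyapunov exponents of an $A$-ergodic measure are linear functionals $\lambda$ on $\mathfrak a$. Write $m(\lambda)\ge0$ for the multiplicity of $\lambda$, so that $\sum m(\lambda)=\dim M$.

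**Theorem B.** Let $\mu$ be an admissible, $A$-invariant, $A$-ergodic measure, and let $\mathfrak h$ be the Lie algebra of its stabilizer in $G$. For every root $\beta$,
$$m(\beta)\ \ge\ \dim\mathfrak g_\beta-\dim(\mathfrak h\cap\mathfrak g_\beta).$$

Brown, Rodriguez Hertz and Wang [BRW22] obtain one exponent positively proportional to $\beta$ when the right side is nonzero. For measures invariant under a minimal parabolic subgroup, [ABZ] obtain two when the root space is large enough. They make up the remaining deficit with superrigidity for Levi factors, the high entropy method, a classification of small real representations, and computations for each family.

Theorem B makes all these additions unnecessary. Its proof also avoids the nonresonance theorem of [BRW22], the entropy theory of coarse Lyapunov foliations, and all absolute continuity arguments. We remove the fiber directions of a stable manifold one at a time, and show that each removal costs at most one dimension of $\mathfrak g_\beta$.

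### Results used

Besides standard ergodic theory and Lie theory, we use the following. The first three form the general reduction that [ABZ] also use.

- **(I1)** [BFH26, Theorem D]. If $\Gamma$ is irreducible and $\alpha$ does not have uniform subexponential growth of derivatives, then some admissible $A$-invariant measure has a nonzero fiberwise exponent.
- **(I2)** [BFH22, §2; dlS; BDZ, Proposition 5]; see [BFH26, §1]. If $\alpha$ has uniform subexponential growth of derivatives, it preserves a continuous Riemannian metric. If also $\dim M<v(G_{\rm cpt})$, its image is finite.
- **(I3)** Zimmer's cocycle superrigidity [FM]. Let $n(G)$ be the least dimension of a nontrivial real representation of $\mathfrak g$. If $\dim M<n(G)$, the fiberwise exponents of every $G$-invariant measure vanish. One has $n(G)>v(G)$ [St].
- **(I4)** The Ledrappier–Young theorem [LY], in the form of [BRW23, Part 2], which applies to $X$ by [BRW22, §2]. Suppose $T\in A$ acts ergodically on an admissible measure $\mu$. There is a measurable partition $\zeta$ such that $T^k\zeta$ increases to the point partition as $k\to\infty$, the atoms $(T^{-k}\zeta)(x)$ exhaust the stable manifold of $x$, and $h_\mu(T)=H(T\zeta\mid\zeta)<\infty$.
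- **(I5)** Schmidt [Sc]; see [Br]. If the Birkhoff sums of a real measurable function over a probability-preserving automorphism have tight distributions, the function is a measurable coboundary.

Lemma 1 and the entropy count in §6.2 are ideas of [ABZ], reproved here. The use of ergodic components of a singular element goes back to Katok and Spatzier [KS]. Random grids are borrowed from harmonic analysis [NTV]. Lemma 8 combines arguments of Furstenberg [Fu] and Tyler [Ty] with an easy case of Ledrappier's invariance principle [Le].

## 2. Theorem B implies Theorem A

Let $N^+$ be the group generated by the positive root spaces.

**Lemma 1.** If some admissible $A$-invariant measure has a nonzero exponent, so does some admissible, $AN^+$-invariant, $A$-ergodic measure.

*Proof.* List the positive roots $\beta_1,\beta_2,\dots$ by decreasing height. The groups $U_k=\exp\bigoplus_{i\le k}\mathfrak g_{\beta_i}$ are normal in $AN^+$. By Moore's theorem and the Mautner phenomenon, the $A$-ergodic components of an admissible $AU_k$-invariant measure are admissible and $U_k$-invariant. So it suffices to pass from an $A$-ergodic, $U_{k-1}$-invariant $\mu$ with a nonzero exponent to an $AU_k$-invariant measure with a nonzero exponent.

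Suppose some exponent $\lambda$ of $\mu$ is not a multiple of $\beta_k$. Choose $c\in\exp\ker\beta_k$ with $\lambda(\log c)>0$. The average top exponent of $c$ is affine and upper semicontinuous on $c$-invariant measures. Hence the admissible measures invariant under $c$ and $U_{k-1}$, for which it is at least $\lambda(\log c)$, form a nonempty compact convex set. The solvable group generated by $A$ and $\exp\mathfrak g_{\beta_k}$ commutes with $c$ and normalizes $U_{k-1}$, so it preserves this set. A fixed point is the required measure.

Otherwise, by Theorem B, $\mathfrak h$ contains $\mathfrak g_\gamma$ for every root $\gamma\notin\mathbb R\beta_k$. These spaces generate an ideal, which meets every simple factor by the rank assumption. So $\mu$ is already $G$-invariant. ∎

*Proof of Theorem A.* By (I2), it suffices to prove uniform subexponential growth of derivatives. This can be checked on the irreducible factors of $\Gamma$ [BFH26, §2.1], and passing to a factor does not decrease $v(G)$. So assume that $\Gamma$ is irreducible and the growth condition fails. Take $\mu$ from (I1) and Lemma 1.

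Since $\mathfrak h\supset\mathfrak a$, it is the sum of its intersections with $\mathfrak g_0$ and the root spaces. Suppose $\beta>0$ and $0\ne Y\in\mathfrak h\cap\mathfrak g_{-\beta}$. Then $Y$ and its image in $\mathfrak g_\beta$ under the Cartan involution generate a copy of $\mathfrak{sl}_2$ in $\mathfrak h$. Its Weyl element preserves $\mathfrak h$ and maps $\mathfrak g_\beta$ onto $\mathfrak g_{-\beta}$, so $\mathfrak g_{-\beta}\subset\mathfrak h$. Thus $\mathfrak q=\mathfrak g_0+\mathfrak h$ is a parabolic subalgebra, and Theorem B gives
$$\operatorname{codim}\mathfrak q\le\sum_{\beta<0}m(\beta)\le\dim M.$$

If $\dim M<v(G)$, then $\mathfrak q=\mathfrak g$. If $\dim M=v(G)$ and $\mathfrak q\neq\mathfrak g$, every exponent is a negative root. This is impossible when a volume density is preserved, since the exponents then sum to zero.

In both cases $\mathfrak h$ contains every root space. So $\mu$ is $G$-invariant, contradicting (I3). ∎

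## 3. Entropy of equivalence relations

Sections 3–5 are purely measure-theoretic. Let $T$ be an automorphism of a standard probability space $(X,\mu)$. "Relation" means Borel equivalence relation, and null subsets of $X$ are discarded freely. We identify a partition with its relation, so $\cap$ denotes common refinement.

For a relation $Q$, put $Q_k=\{(x,y):(T^kx,T^ky)\in Q\}$. Let $\mathcal I(Q)$ be the σ-algebra of $Q$-saturated sets modulo null sets, and write $H(D\mid Q)=H(D\mid\mathcal I(Q))$. Here $Q$ need not be a measurable partition. For $H(D)<\infty$, the reverse martingale theorem gives
$$Q^j\uparrow Q\quad\Longrightarrow\quad H(D\mid Q^j)\to H(D\mid Q).\tag{2}$$

A *window* for a $T$-invariant relation $R$ is a measurable partition $\zeta$ such that $\zeta_{-1}\subset\zeta$ has countable index, $\bigcup_k\zeta_k=R$, and $\bigcap_k\zeta_k$ is the diagonal. The model is (I4). Put $h(R)=H(\zeta_{-1}\mid\zeta)$, and give the class $R(x)$ the measure class of $\sum_{k\ge0}2^{-k}\mu_x^{\zeta_k}$.

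**Lemma 2.** Neither $h(R)$ nor this measure class depends on the window.

*Proof.* The intersection of two windows is a window, so consider windows $\zeta'\subset\zeta$. Each $R$-class is a countable union of $\zeta'$-atoms. Hence $f(x)=-\log\mu_x^\zeta(\zeta'(x))$ is finite, and $\mu_x^{\zeta'}$ is the normalized restriction of $\mu_x^\zeta$. This proves the claim about measure classes.

Let $I,I'\ge0$ be the information functions defining the two entropies. Computing $\mu_x^\zeta(\zeta'_{-1}(x))$ in two ways gives $f+I'=I+f\circ T^{-1}$. Birkhoff's theorem and recurrence give $\int I=\int I'$. ∎

From now on $R$ has a window $\zeta$ and $h(R)<\infty$. If $R'\subset R$ is $T$-invariant and $\zeta\cap R'$ is a measurable partition, then $\zeta\cap R'$ is a window for $R'$, and $h(R')\le h(R)$.

A *strip* is a relation $Q\subset R$ such that $\bigcup_kQ_k=R$ and $Q_{-1}=Q\cap D$ for a partition $D$ of finite entropy, its *digit*. Put $Q_{-\infty}=\bigcap_kQ_k$. Shifts and finite intersections of strips are strips. One should picture a stable manifold cut into slabs by one coordinate, with $D$ the next digit of that coordinate.

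**Lemma 3.** Let $Q,Q'$ be strips with digits $D,D'$.

- (a) $H(D\mid Q)=h(R)-h(Q_{-\infty})$.
- (b) If $Q'_{-\infty}\subset Q_{-\infty}$, then $H(D\mid Q\cap Q'_{-m})\to0$ as $m\to\infty$.
- (c) If $C$ is a partition coarser than $D$, then $H(C\mid Q\cap Q'_{-\infty})\ge H(C\mid Q)-H(D')$.

*Proof.* (a) The relation $\zeta_k\cap Q$ has countable index in $\zeta_k$. It is therefore a measurable partition: its atoms are distinguished by the normalized restrictions of the measures $\mu_x^{\zeta_k}$. It is a window for $R$, so Lemma 2 and the chain rule give
$$h(R)=H(D\mid\zeta_k\cap Q)+H(\zeta_{-1}\mid\zeta\cap Q_{-k-1}).$$
Let $k\to\infty$, using (2) for the first term and martingale convergence for the second.

(b) Apply (a) to $Q'$ and to $Q\cap Q'_{-m}$. The right sides agree. The chain rule and a shift by $m$ then give
$$H(D'\mid Q')\ge H(D\mid Q\cap Q'_{-m})+H(D'\mid Q_{m-1}\cap Q').$$
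By (2), the last term tends to $H(D'\mid Q')$.

(c) Put $R'=Q'_{-\infty}$. Then $Q\cap R'$ is a strip for $R'$, and $h(Q_{-\infty}\cap R')\le h(Q_{-\infty})$. By (a),
$$H(D\mid Q)-H(D\mid Q\cap R')\le h(R)-h(R')=H(D'\mid Q')\le H(D').$$
The left side is a conditional mutual information, so replacing $D$ by $C$ cannot increase it. ∎

## 4. One coordinate

### 4.1. Systems and cocycles

A *system* consists of $(X,\mu,T,R)$ as above and a measure-preserving automorphism $b$ that commutes with $T$, preserves $R$, and satisfies:

> **(E)** Every $b$-invariant measurable function is constant on $R$-classes.

A system can be restricted to any set of positive measure invariant under $T$ and $b$.

An *affine cocycle of exponent* $\lambda<0$ consists of a measurable Euclidean vector bundle $V$, commuting linear lifts of $T$ and $b$, and affine bijections $\varphi_{xy}:V_y\to V_x$ for $(x,y)\in R$. Write $t(x,y)=\varphi_{xy}(0)$, and $d\varphi_{xy}$ for the linear part. We require:

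- $\varphi_{xy}\varphi_{yz}=\varphi_{xz}$, and $\varphi$ is equivariant under $T$ and $b$;
- $\log\|T^{\pm1}|_{V_x}\|$ is integrable, and $\frac1k\log|T^kv|\to\lambda$ uniformly over unit vectors $v\in V_x$;
- for $(x,y)\in R$, both $|t(T^kx,T^ky)|$ and $\log\|d\varphi_{T^kx,T^ky}^{\pm1}\|$ tend to $0$ exponentially.

Choose measurably a point in each $\zeta$-atom, and transport by $\varphi$ to that point. This shows that $\ker t=\{t=0\}$ is a relation with window $\zeta\cap\ker t$.

The same device applies to extensions. Suppose $T$, $b$ and $\varphi$ induce measure-preserving maps between the fibers of a bundle of probability spaces over $X$. Then $R$, its windows, and their conditional measures lift to the total space. Entropies are unchanged, though (E) may fail there. We keep the same names for lifted objects.

A *flat cocycle* is a map $\theta:R\to\mathbb R^d$ such that
$$\theta(x,z)=\theta(x,y)+\theta(y,z),\qquad\theta(bx,by)=\theta(x,y),\qquad\theta(Tx,Ty)=\Delta(x)\theta(x,y).$$
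Here $\Delta$ is a $b$-invariant positive diagonal matrix, and the logarithm of each diagonal entry is integrable with constant negative Birkhoff average. If $\Delta=e^{\lambda_0}\mathrm{Id}$, we say that $\theta$ has *constant rate* $\lambda_0$. Each coordinate of $\theta$ defines an affine cocycle of rank one, acting by translations.

The *range* $Z_x(R)$ of $\theta$ is the closed essential range of $\theta(x,\cdot)$ on $R(x)$.

**Lemma 4.** In a system, $Z_x=Z_x(R)$ is a linear subspace, $Z_{bx}=Z_x$, and $\theta(x,y)\in Z_x$ for $(x,y)\in R$.

*Proof.* Lemma 2 gives $Z_{bx}=Z_x$. So (E) gives $Z_x=Z_y=Z_x-\theta(x,y)$ for $(x,y)\in R$. Hence $Z_x$ is a closed group containing these values.

If $Z_x$ is disconnected, the distance from $0$ to its other components is finite and positive. As $Z_{Tx}=\Delta(x)Z_x$, this distance tends to $0$ along the $T$-orbit. This contradicts Poincaré recurrence. ∎

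### 4.2. Random grids

Fix an integer $q\ge2$. A *grid* is a bi-infinite sequence of partitions of $\mathbb R$ into equal half-open intervals, each partition obtained from the previous one by cutting every interval into $q$ parts. In a *random grid*, the lengths are $q^{s+j}$, $j\in\mathbb Z$, with the *scale* $s$ uniform in $[0,1)$. Given $s$, the position of $0$ in its interval is uniform at every level. This law is invariant under orientation-preserving affine maps.

Let $(V,\varphi)$ be an affine cocycle of rank one that is *oriented*, meaning that $T$, $b$ and $\varphi$ preserve an orientation. Put $\rho(x)=\log\|T|_{V_x}\|$. Extend $X$ to the space of pairs $\hat x=(x,\omega)$, where $\omega$ is a random grid on $V_x$. Let $J_k(\hat x)$ be the interval of $\omega$ that contains $0$ and whose image under $T^k$ has length in $[1,q)$. Define subrelations of the lifted $R$:
$$Q=\{\varphi_{xy}J_k(\hat y)=J_k(\hat x)\ \ \forall k\ge0\},\qquad L=\{|\varphi_{xy}J_k(\hat y)|=|J_k(\hat x)|\ \ \forall k\ge0\}.$$
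Define the integer $P(\hat x)$ by $|J_{-1}|=q^{-P}|J_0|$. Let $D$ record $P$ and, when $P>0$, which of the $q^P$ subintervals of $J_0$ is $J_{-1}$.

**Lemma 5.** The relations $Q$ and $L$ are strips with digits $D$ and $P$. Moreover $Q_{-\infty}\subset\ker t$, and $H(P)\to0$ as $q\to\infty$. Finally,
$$h(R)-h(\ker t)\le\int|\rho|\,d\mu.\tag{3}$$
The map $b$ plays no role in this lemma.

*Proof.* By construction $Q_{-1}=Q\cap D$ and $L_{-1}=L\cap P$. Since the scale is uniform, $\mathbb E|P|=\int|\rho|\,d\mu/\log q$. Hence $H(P)$ is finite and tends to $0$, and $H(D)\le H(P)+\int|\rho|\,d\mu$.

Both $\log_q|J_0|$ and the relative position of $0$ in $J_0$ are uniform in $[0,1)$. By Borel–Cantelli, their values at $T^k\hat x$ lie in $[k^{-2},1-k^{-2}]$ for large $k$. The map $\varphi_{T^kx,T^ky}$ is exponentially close to a linear isometry, so it eventually matches the two intervals. Thus $\bigcup Q_k=R$, and the same follows for $L\supset Q$.

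The intervals $J_k$ shrink to $0$ as $k\to-\infty$, so $Q_{-\infty}\subset\ker t$. Lemma 3(a) gives $h(R)-h(\ker t)\le H(D)$. Let $q\to\infty$. ∎

Now let $\theta$ be a flat cocycle. Give its coordinates independent grids, with strips $Q^1,\dots,Q^d$, and fix integers $k_j$. Lengths match automatically here. So $Q^*=\bigcap_jQ^j_{k_j}$ consists of the related pairs for which $\theta(x,y)$ lies in the box
$$B(\hat x)=\prod_j\ \bigcap_{k\ge k_j}J_k^j(\hat x).$$

**Lemma 6.** If $Z_x=\mathbb R^d$ almost everywhere, the relative position $p\in[0,1)^d$ of $0$ in $B$ is uniform and independent of $\mathcal I(Q^*)$.

*Proof.* Let $e$ denote the $b$-ergodic component of $x$. The map $b$ acts trivially on the grids $\omega$, and the side lengths of $B$ depend only on $e$ and the scales. Hence $p$ is uniform, and $b$ preserves $p$ and $Q^*$.

Let $F$ be bounded and $Q^*$-invariant. Averaging $F$ along $b$ does not change its integrals against functions of $p$. So we may assume $F=F(e,\omega)$. By (E) and $Q^*$-invariance, for almost every $e$ the function
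$$z\mapsto\int 1_{B(e,\omega)}(z)\,|F(e,\omega-z)-F(e,\omega)|\,d\omega$$
vanishes on a dense set of values $z=\theta(x,y)$. It is continuous, by continuity of translation in $L^1$, so it vanishes identically.

Replacing $\omega$ by $\omega-z$, with $z$ uniform in $B$, resamples $p$ and changes nothing else. It also leaves $F$ unchanged. So $F$ is independent of $p$. ∎

### 4.3. A coordinate that determines another does so linearly

**Proposition 7.** In a system, let $u$ be a flat cocycle of constant rate $\lambda_0$ and range $\mathbb R$. Let $(V,\varphi)$ be an oriented affine cocycle of rank one and exponent $\lambda$, with $\ker t\subset\ker u$. Then $\lambda=\lambda_0$, and $u(x,\cdot)$ is a linear function of $t(x,\cdot)$ for almost every $x$.

The idea is that a short $t$-interval determines the next digit of $u$, while a long one says nothing about it. Since $b$ preserves $u$, it cannot turn short intervals into long ones.

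*Proof.* Put $c=|\lambda_0|$. Give $u$ a grid of base $q_0\ge e^c$, with strip $S$, digit $D$ and level change $P_u$. Then $S_{-\infty}=\ker u$.

The function $P_u\in\{0,1\}$ depends only on the scale, so it is $R$-invariant. It equals $1$ with probability $c/\log q_0$. In that case $D$ is the first base-$q_0$ digit of the position of $0$ in $J_0$. By Lemma 6,
$$H(D\mid S)=H(D\mid P_u)=c.$$

**Step 1: the functions $\sigma_n(x)=\log\|b^n|_{V_x}\|$ have tight distributions.**

Fix $\varepsilon>0$. Give $V$ an independent grid, with strips $Q$ and $L$, whose base $q$ is so large that the digit of $L$ has entropy less than $\varepsilon$. By Lemma 3(b) and (2), there is an $m$ such that
$$H(D\mid S\cap Q_{-m})<\varepsilon,\qquad H(D\mid S\cap Q_m)>c-\varepsilon.\tag{4}$$

Fix $n\in\mathbb Z$, and let $Q'$ be the pullback of $Q_m$ by $b^n$. Since $b$ preserves $S$ and $D$, we have $H(D\mid S\cap Q')>c-\varepsilon$. Put $W=S\cap Q'\cap L_{-\infty}$. Lemma 3(c) gives
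$$H(D\mid W)>c-2\varepsilon.\tag{5}$$

In the grid on $V_x$, let $J'(\hat x)=b^{-n}J_m(b^n\hat x)$. Consider the event
$$\Omega=\{\,|J'|\le|J_k|\ \text{ for all }k\ge-m\,\}.$$
For a pair in $W$, the map $\varphi_{xy}$ matches the intervals $J'$ and the lengths of all the $J_k$. So $\Omega$ is $W$-saturated. On $\Omega$, the intervals $J_k$ with $k\ge-m$ are ancestors of $J'$, so they match too. Thus $W\subset S\cap Q_{-m}$ on $\Omega$.

We now bound $H(D\mid W)$ from above. On $\Omega$, use the first inequality in (4). Off $\Omega$, condition only on $P_u$, and note that $\Omega$ is independent of the grid of $u$. This gives
$$H(D\mid W)\le\varepsilon+c\,(1-\mu(\Omega)).$$
With (5), we get $\mu(\Omega)\le3\varepsilon/c$.

By the definition of the intervals, $\Omega$ contains the event $\sigma_n(T^mx)\ge K(x)$, where
$$K(x)=\log q-\log\|T^m|_{V_x}\|+\sup_{k\ge-m}\log\|T^k|_{V_x}\|.$$
This function is finite and independent of $n$. Hence $\mu(\sigma_n\ge r)\le3\varepsilon/c+\mu(K>r)$ for all $n$ and $r$. Since $\sigma_{-n}=-\sigma_n\circ b^{-n}$ and $\varepsilon$ is arbitrary, tightness follows.

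**Step 2: after a change of norm, $t$ is flat.**

By (I5), $b$ preserves a norm $e^{f(x)}|\cdot|$. In this norm $T$ scales by $e^{\rho'}$, where $\rho'=\rho+f\circ T-f$. The function $\rho'$ is $b$-invariant, because $T$ and $b$ commute.

We normalize $f$ to make $\rho'$ integrable. Let $\mathcal E$ be the σ-algebra of $b$-invariant sets. On each $b$-ergodic component, let $\tau(f)$ be the average over $[\frac14,\frac34]$ of the quantile function of $f$. The operation $\tau$ commutes with $T$ and with adding $b$-invariant functions. Since the quantile coupling minimizes $L^1$ distance,
$$|\tau(f_1)-\tau(f_2)|\le2\,\mathbb E(|f_1-f_2|\mid\mathcal E).$$
Replace $f$ by $f-\tau(f)$. Applying $\tau$ to $f+\rho'=f\circ T+\rho$ gives $|\rho'|\le2\,\mathbb E(|\rho|\mid\mathcal E)$. So $\rho'$ is integrable. Being cohomologous to $\rho$, it has Birkhoff average $\lambda$.

In the new norm, the logarithmic dilation of $\varphi_{xy}$ is
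$$\log\|d\varphi_{xy}\|+f(x)-f(y).$$
It is $T$-invariant, since $\rho'(x)=\rho'(y)$ by (E). It also tends to $0$ in measure along $T$-orbits of pairs, since the partitions $\zeta_{-k}$ increase to the point partition. So it vanishes for almost every pair. By the cocycle identity, it vanishes for all pairs outside a null subset of $X$.

Trivializing $V$ by its new positive unit vectors now makes $t$ flat.

**Step 3: conclusion.**

Let $Z_x\subset\mathbb R^2$ be the range of the flat cocycle $(u,t)$, and let $Q$ now be the strip of the flat cocycle $t$. Suppose $Z_x=\mathbb R^2$ on a set of positive measure, and restrict to this invariant set. Lemma 6 gives $H(D\mid S\cap Q_{-m})=c$ for every $m$, contradicting Lemma 3(b).

So $Z_x$ is a line on which $u$ is nonzero. Since $\ker t\subset\ker u$, the coordinate $t$ is also nonzero on it. Thus $u(x,\cdot)=\chi(x)t(x,\cdot)$ with $\chi(x)\ne0$. Finally, $\chi(Tx)e^{\rho'(x)}=e^{\lambda_0}\chi(x)$, so recurrence gives $\lambda=\lambda_0$. ∎

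## 5. Several coordinates

**Lemma 8.** Let $(V,\varphi)$ be an affine cocycle of positive rank over a system. After splitting $X$ into countably many invariant pieces, there is an extension as in §4.1 that satisfies (E), over which $V$ has a cooriented hyperplane field preserved by $T$, $b$ and $d\varphi$.

*Proof.* Measurable fields of probability measures $\nu_x$ on the projective spaces $\mathbb P(V_x^*)$ form a weak\* compact convex set. Those preserved by $d\varphi$ along $\zeta_k$-atoms form a nonempty closed convex subset, decreasing in $k$. The intersection of these subsets is preserved by $T$ and $b$. By Markov–Kakutani, some field $\nu$ is preserved by $T$, $b$ and $d\varphi$.

Let $r$ be the least dimension of a subspace of $V_x^*$ with positive $\nu_x$-mass. Distinct $r$-dimensional subspaces meet in null sets. So finitely many of them, $\Lambda_1,\dots,\Lambda_j$, have the largest mass. We may assume $r$ and $j$ are constant.

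Each $\Lambda_i$ has a canonical conformal structure. Indeed, the function $g\mapsto\int_{\mathbb P\Lambda_i}\log(|gv|/|v|)\,d\nu_x$ on $\mathrm{SO}(r)\backslash\mathrm{SL}(r,\mathbb R)$ is strictly convex and tends to infinity along every geodesic ray, because proper subspaces have mass zero. So it has a unique minimum.

Let $X'$ be the bundle whose fiber is the disjoint union of the spheres of rays in the $\Lambda_i$, with uniform measure. The maps $T$, $b$ and $d\varphi$ act on fibers by isometries. The kernel of a ray gives the required hyperplane field.

It remains to check (E). Trivialize $X'=\{(x,s)\}$ isometrically, so that transport along $\zeta$-atoms fixes $s$. For $k\ge0$, the map $T^k$ then acts on $s$ by a $\zeta$-measurable isometry. Let $\mathcal E'$ be the σ-algebra of $b$-invariant sets of $X'$, and regard each $\zeta_k$ as a σ-algebra pulled back from $X$.

Let $\Phi$ be an equivariant map from the fiber to a finite-dimensional unitary representation of its compact isometry group. By $T$-invariance, the martingale
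$$\mathbb E(\Phi(s)\mid\zeta_{-k}\vee\mathcal E'),\qquad k\ge0,$$
has constant $L^2$ norm. It is therefore constant in $k$. By Peter–Weyl, $s$ is independent of $x$ given $\zeta\vee\mathcal E'$.

For bounded $\mathcal E'$-measurable $F$, the function $\mathbb E(F\mid x)$ is $b$-invariant, hence $\zeta$-measurable by (E). So $\mathcal E'$ is independent of $x$ given $\zeta$.

Together, these facts show that $(s,\mathcal E')$ is independent of $x$ given $\zeta$. Thus $\int F(x,s)\psi(s)\,ds$ is $\zeta$-measurable for every continuous $\psi$. Hence $F$ is constant on the lifted $\zeta$-atoms. Applying this to every $F\circ T^{-k}$ gives (E). ∎

**Proposition 9.** In a system, let $u:R\to\mathbb R^d$ be a flat cocycle of constant rate $\lambda_0$, and let $(V,\varphi)$ be an affine cocycle of exponent $\lambda$. The ranges of $u$ satisfy
$$\dim Z_x(R)-\dim Z_x(\ker t)\le\begin{cases}\operatorname{rank}V&\text{if }\lambda=\lambda_0,\\0&\text{otherwise.}\end{cases}$$

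*Proof.* The extension in Lemma 8 does not change ranges. Let $V'$ be its hyperplane field. Then $\varphi$ induces an oriented affine cocycle on $V/V'$. On the kernel of that cocycle, $\varphi$ restricts to an affine cocycle on $V'$ whose kernel is $\ker t$. Both have exponent $\lambda$. By induction, we may assume $V$ is oriented of rank one.

The subspaces $Z_x(\ker t)\subset Z_x(R)$ are invariant under $T$ and $b$, hence constant on $R$-classes. Restrict to the set where they differ. Choose a functional $\ell_x$, as a Borel function of this pair, that vanishes on the first but not on the second.

Proposition 7 applies to $\ell_x(u(x,y))$. It gives $\lambda=\lambda_0$ and shows that this cocycle is a multiple of $t(x,y)$. Any two such functionals are therefore proportional on $Z_x(R)$. So the dimensions differ by one. ∎

## 6. Proof of Theorem B

Return to the suspension $X$, and fix $\mu$ and $\beta$.

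### 6.1. The system

Choose $\mathbf b\in\ker\beta$ on which no root outside $\mathbb R\beta$ vanishes. By the rank assumption, $\mathbf b$ has a nonzero component in each simple factor. So $b=\exp\mathbf b$ is ergodic on $G/\Gamma$, by Moore's theorem.

Choose $\mathbf a$ near $\mathbf b$ such that:

- $\beta(\mathbf a)<0$, and every root outside $\mathbb R\beta$ has the same sign on $\mathbf a$ as on $\mathbf b$;
- no fiberwise exponent other than $\beta$ takes the value $\beta(\mathbf a)$ at $\mathbf a$;
- $T=\exp\mathbf a$ is ergodic for $\mu$.

The last two conditions hold for almost every $\mathbf a$, the last by [PS].

List the roots negative on $\mathbf a$ as $\beta_1,\dots,\beta_r$. Put the multiples of $\beta$ first, and order each of the two groups by increasing $|\beta_i(\mathbf a)|$. The groups $N_i=\exp\bigoplus_{j>i}\mathfrak g_{\beta_j}$ form a central series of the stable group $N=N_0$.

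The distance to a base point of $G/\Gamma$ changes by a bounded amount under $T$, so it is $o(k)$ along almost every orbit. For almost every $x=[g,p]$ we can therefore choose $\gamma_k\in\Gamma$ with $|T^kg\gamma_k|=o(k)$. Put $f_k=\alpha(\gamma_k)^{-1}$. The maps $f_{k+1}f_k^{-1}$ and their inverses have $C^{1+\kappa}$ norm $e^{o(k)}$. So do the coordinate changes between two choices of $(\gamma_k)$.

Call $\limsup\frac1k\log|z_k|$ the *rate* of a sequence $(z_k)$. The stable manifold of $x$ consists of the points $y=[ng,p']$ such that $n\in N$ and $f_kp'-f_kp$ has negative rate. We call this rate the *fiber rate* of $(x,y)$. The element $n=n(x,y)$ is unique, since $N$ acts freely at $T$-recurrent points of $G/\Gamma$. The same sequence $(\gamma_k)$ serves for $x$, $y$ and $bx$, and after a shift for $Tx$.

Let $R$ relate points that lie on the same stable manifold and in the same $b$-ergodic component. Let $\mathcal E$ be the σ-algebra of $b$-invariant sets, and take $\zeta$ from (I4). Then $\zeta\vee\mathcal E$ is a window for $R$, and we have a system.

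Put $R^i=R\cap\{n\in N_i\}$. On $R^{i-1}$, the $\mathfrak g_{\beta_i}$-component $u_i$ of $\log n$ is additive. Its kernel is $R^i$, and $T$ multiplies it by $e^{\beta_i(\mathbf a)}$. For the index $i$ with $\beta_i=\beta$, write $u=u_i$ and $R'=R^{i-1}$. Then $u$ is a flat cocycle on $R'$ of constant rate $\beta(\mathbf a)$.

### 6.2. The range of $u$ on $R'$ is $\mathfrak g_\beta$

First, for every $T$-invariant σ-algebra $\mathcal A$,
$$H(T\zeta\mid\zeta\vee\mathcal A)=h_\mu(T\mid\mathcal A).\tag{6}$$
To see this, take finite partitions $\eta\le\xi\le T\zeta$, and put $\xi^+=\bigvee_{k\ge1}T^{-k}\xi\le\zeta$. The inequality "$\le$" follows from $H(\xi\mid\zeta\vee\mathcal A)\le H(\xi\mid\xi^+\vee\mathcal A)$. For the converse, monotonicity of conditional mutual information gives
$$H(\eta\mid\xi^+)-H(\eta\mid\xi^+\vee\mathcal A)\le h_\mu(T,\xi)-h_\mu(T,\xi\mid\mathcal A).$$
Let $\xi\uparrow T\zeta$, then $\eta\uparrow T\zeta$, and use (I4).

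Let $\mathcal B$ be the σ-algebra pulled back from $G/\Gamma$. It is independent of $\mathcal E$, because $b$ is ergodic on $G/\Gamma$. By (6) and the Abramov–Rokhlin formula,
$$h(R)-h(R^r)=h_\mu(T\mid\mathcal E)-h_\mu(T\mid\mathcal E\vee\mathcal B)=h_{\rm Haar}(T)=\sum_i|\beta_i(\mathbf a)|\dim\mathfrak g_{\beta_i}.$$
On the other hand, applying (3) to one coordinate of $u_i$ at a time gives
$$h(R^{i-1})-h(R^i)\le|\beta_i(\mathbf a)|\dim\mathfrak g_{\beta_i}.$$
So equality holds for every $i$.

The range of $u$ is $T$-invariant, hence constant. If it were a proper subspace, fewer coordinates would suffice and the corresponding inequality would be strict. Thus $Z_x(R')=\mathfrak g_\beta$.

### 6.3. Removing the fiber directions

For real $\lambda$, let $E_\lambda(x)\subset T_pM$ be the fiberwise Oseledets space of $T$. It is zero if $\lambda$ is not an exponent. The following is the usual first-order linearization along a stable manifold.

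**Lemma 10.** Suppose $(x,y)$ has fiber rate at most $\lambda<0$. For each $w\in E_\lambda(y)$ there is a unique $v\in E_\lambda(x)$ such that
$$(f_kp'+Df_k\,w)-(f_kp+Df_k\,v)\quad\text{has rate}<\lambda.\tag{7}$$
The maps $\varphi_{xy}(w)=v$ form an affine cocycle of exponent $\lambda$ on such pairs. Its kernel consists of the pairs of fiber rate less than $\lambda$.

*Proof.* Uniqueness holds because $Df_k\,v$ has rate exactly $\lambda$ for $0\ne v\in E_\lambda(x)$.

For existence, let $z_k$ be the orthogonal projection of $f_kp'+Df_k\,w-f_kp$ to $T_{f_kp}M$. It has rate at most $\lambda$. By Taylor's formula, both the projection error and
$$z_{k+1}-D(f_{k+1}f_k^{-1})z_k$$
have rate at most $(1+\kappa)\lambda$. Write $z_k=\sum_\nu Df_k\,v_k^\nu$ with $v_k^\nu\in E_\nu(x)$. The Oseledets projections along the orbit have norm $e^{o(k)}$. Hence $v_{k+1}^\nu-v_k^\nu$ has rate at most $(1+\kappa)\lambda-\nu$.

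For $\nu<\lambda$, it follows that $Df_k\,v_k^\nu$ has rate at most $\max\{\nu,(1+\kappa)\lambda\}<\lambda$. For $\nu\ge\lambda$, the sequence $v_k^\nu$ has a limit $v^\nu$, and $Df_k(v_k^\nu-v^\nu)$ has rate at most $(1+\kappa)\lambda$. The bound on $z_k$ forces $v^\nu=0$ for $\nu>\lambda$. So $v=v^\lambda$ satisfies (7).

By Taylor's formula, (7) does not depend on the choice of $(\gamma_k)$. Uniqueness then shows that $\varphi$ is affine, equivariant and a cocycle, and identifies its kernel.

Finally, subtracting the case $w=0$ from (7) shows that $Df_k\,w$ and $Df_k(d\varphi_{xy}w)$ differ by an exponentially small relative error. So do the metrics (1) at $T^kx$ and $T^ky$. Also $Df_k\,t(x,y)$ decays exponentially. This verifies the last condition in the definition of an affine cocycle. ∎

Applying the lemma when $E_\lambda=0$ shows that every finite negative fiber rate is an exponent. Fiber rate $-\infty$ forces $p=p'$, since $f_k^{-1}$ has Lipschitz constant $e^{O(k)}$.

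Start with $R'$, and take the kernels of these cocycles for the negative exponents in decreasing order. We end with
$$R''=\{(x,y)\in R':y=n(x,y)\,x\}.$$
By Proposition 9, the range of $u$ can drop only at the exponent $\beta(\mathbf a)$, whose multiplicity is $m(\beta)$. Hence
$$\dim Z_x(R'')\ge\dim\mathfrak g_\beta-m(\beta).\tag{8}$$

### 6.4. The remaining range preserves $\mu$

Let $N_\beta$ be the centralizer of $b$ in $N$. Let $\mu_x$ be the $b$-ergodic component of $x$, and let $U_x$ be its stabilizer in $N_\beta$. This is a closed group, and $U_{Tx}=TU_xT^{-1}$.

The recurrence argument of Lemma 4 shows that $U_x$ is connected. The map $\operatorname{Ad}T$ is diagonalizable with positive eigenvalues, so its recurrent points in a Grassmannian are fixed. Hence $U_{Tx}=U_x$. By ergodicity, $U_x$ is a constant group $U$. It preserves almost every $\mu_x$, so it preserves $\mu$.

Take $(x,y)\in R''$ with both points generic for $\mu_x=\mu_y$. Write $n(x,y)=n'n_\beta$, where $n_\beta\in N_\beta$ and $b^kn'b^{-k}$ tends to the identity. Then
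$$b^ky=(b^kn'b^{-k})\,n_\beta\,b^kx.$$
Comparing orbit averages gives $(n_\beta)_*\mu_x=\mu_x$. So $n_\beta\in U$ and $\log n_\beta\in\mathfrak h$.

The vector $u(x,y)$ is the $\mathfrak g_\beta$-component of $\log n_\beta$. It lies in $\mathfrak h$, because $\mathfrak h\supset\mathfrak a$. Therefore $Z_x(R'')\subset\mathfrak h\cap\mathfrak g_\beta$, and (8) proves Theorem B. ∎

## References

- [ABZ] J. An, A. Brown, Z. Zhang, *Zimmer's conjecture for non-split semisimple Lie groups*, arXiv preprint, November 2024.
- [BDZ] A. Brown, D. Damjanović, Z. Zhang, *$C^1$ actions on manifolds by lattices in Lie groups*, Compos. Math. 158 (2022).
- [BFH22] A. Brown, D. Fisher, S. Hurtado, *Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)*, Ann. of Math. 196 (2022).
- [BFH26] A. Brown, D. Fisher, S. Hurtado, *Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles*, Geom. Funct. Anal. (2026); arXiv:2105.14541.
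- [Br] R. Bradley, *On a theorem of K. Schmidt*, Statist. Probab. Lett. 24 (1995).
- [BRW22] A. Brown, F. Rodriguez Hertz, Z. Wang, *Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds*, Ann. of Math. 196 (2022); section numbers refer to arXiv:1609.05565.
- [BRW23] A. Brown, F. Rodriguez Hertz, Z. Wang, *Smooth ergodic theory of $\mathbb Z^d$-actions*, J. Mod. Dyn. 19 (2023); arXiv:1610.09997.
- [dlS] M. de la Salle, *Strong property (T) for higher-rank lattices*, Acta Math. 223 (2019).
- [FM] D. Fisher, G. Margulis, *Local rigidity for cocycles*, Surv. Differ. Geom. VIII (2003).
- [Fu] H. Furstenberg, *A note on Borel's density theorem*, Proc. Amer. Math. Soc. 55 (1976).
- [KS] A. Katok, R. Spatzier, *Invariant measures for higher-rank hyperbolic abelian actions*, Ergodic Theory Dynam. Systems 16 (1996).
- [Le] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, Lecture Notes in Math. 1186 (1986).
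- [LM] H. Lee, N. Miller, *Groups with Property (T) and the Zimmer program*, arXiv:2612.17293.
- [LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).
- [LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I*, Ann. of Math. 122 (1985).
- [NTV] F. Nazarov, S. Treil, A. Volberg, *The $Tb$-theorem on non-homogeneous spaces*, Acta Math. 190 (2003).
- [PS] C. Pugh, M. Shub, *Ergodic elements of ergodic actions*, Compos. Math. 23 (1971).
- [Sc] K. Schmidt, *Cocycles on Ergodic Transformation Groups*, Macmillan, 1977.
- [St] G. Stuck, *Low dimensional actions of semisimple groups*, Israel J. Math. 76 (1991).
- [Ty] D. Tyler, *A distribution-free M-estimator of multivariate scatter*, Ann. Statist. 15 (1987).
- [Zh] Z. Zhang, *Zimmer's conjecture for lattice actions: the $\mathrm{SL}(n,\mathbb C)$-case*, arXiv:1809.06224.
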